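\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\td}{trdeg}

\begin{document}
\title[Finiteness of genus-one helicoids]{Finiteness of embedded helicoids with handles: The genus $1$ case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that $\R^3$ contains, up to similarity, only finitely many complete embedded minimal surfaces of genus one with one end. No symmetry or nondegeneracy is assumed. More generally, we show that every solution of the period problem for a minimal torus with one helicoidal end is isolated, whether or not the surface is embedded. We derive two algebraic relations which hold along any curve of solutions, and show that they contradict an Ax--Schanuel inequality for elliptic periods. The conjecture that there is exactly one embedded example remains open.
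\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Lambda=\Z\omega_1+\Z\omega_2$ be a lattice with $\operatorname{Im}(\omega_2/\omega_1)>0$, and let $\wp,\zeta,\sigma$ be its Weierstrass functions, so that $\wp'^2=4\wp^3-g_2\wp-g_3$. The quasi-periods $\eta_j=\zeta(z+\omega_j)-\zeta(z)$ satisfy the Legendre relation $\eta_1\omega_2-\eta_2\omega_1=2\pi i$. Equivalently, there is a number $s=s(\Lambda)$ such that
\begin{equation}\label{eq-s}
\eta_j=s\,\omega_j+\kappa\,\overline{\omega}_j,\qquad \kappa=\frac{\pi}{\operatorname{area}(\C/\Lambda)}.
\end{equation}

In this paper, we study \emph{genus-one helicoids}, that is, complete embedded minimal surfaces in $\R^3$ with genus one and one end. Each of them is conformally a punctured torus $(\C/\Lambda)\setminus\{0\}$.

In genus $0$ the classification is complete. Colding and Minicozzi \cite{CM} proved that complete embedded minimal surfaces of finite topology are proper, and Meeks and Rosenberg \cite{MR} proved that the proper simply connected ones are the plane and the helicoid. A genus-one example was found by Hoffman, Karcher and Wei \cite{HKW}. The existence of an embedded one was proved by Weber, Hoffman and Wolf \cite{WHW}, and by another method by Hoffman and White \cite{HW}. Examples of every genus are due to Hoffman, Traizet and White \cite{HTW}. It is conjectured that the genus-one helicoid is unique up to similarity; see \cite{MR}.

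However, much less is known about an arbitrary genus-one helicoid. Bernstein and Breiner \cite{BB1} proved that it is asymptotic to a helicoid and determined the form of its Weierstrass data (see also \cite{HPR,MP}). They also showed that the space of these surfaces is compact modulo similarities \cite{BB2}, and that each one is invariant under a half-turn \cite{BB3}. Ferrer and Mart\'in \cite{FM} proved a uniqueness theorem for the singly periodic analogue under symmetry assumptions. To our knowledge, it was not known whether genus-one helicoids can occur in continuous families. The period problem consists of four real transcendental equations in four real unknowns, and nothing guarantees that its solutions are nondegenerate. We will show that there are no such families, and hence only finitely many genus-one helicoids.

Let us first state the period problem. Fix $(\epsilon_1,\epsilon_2)\in\{0,\frac12\}^2$, and let
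\[
\cT=\{\omega=(\omega_1,\omega_2)\in\C^2\,|\,\operatorname{Im}(\omega_2/\omega_1)>0,\ 2\notin\Lambda\}.
\]
For $\omega\in\cT$, put $\delta=\epsilon_1\omega_1+\epsilon_2\omega_2$, $\mu=\epsilon_1\eta_1+\epsilon_2\eta_2$, $a=1+\delta$, and
\begin{equation}\label{eq-data}
\begin{gathered}
P=\wp(a),\quad Q=\wp'(a),\quad R=\wp''(a),\quad M=\zeta(a)-\mu+P,\\
G(z)=e^{2\zeta(z)+2\mu z}\,\frac{\sigma(z-a)}{\sigma(z+a)}.
\end{gathered}
\end{equation}
Note that $Q\neq0$ because $2a\notin\Lambda$. The function $G$ is $\Lambda$-periodic, with an essential singularity at $0$. Let $c_j$ be the cycle corresponding to $\omega_j$, and define $N,I\in\C^2$ by
\[
N_j=\eta_j+P\omega_j,\qquad I_j=\oint_{c_j}G(z)\,(\wp(z)-P)\,dz .
\]
The set of solutions of the period problem is
\[
\cH=\{\omega\in\cT\,|\,N\in\R^2,\ I\in i\R^2\}.
\]
Every point of $\cH$ gives a complete immersed minimal torus with one helicoidal end; such surfaces were studied by Bobenko \cite{Bo}. Every genus-one helicoid arises in this way for one of the four choices of $(\epsilon_1,\epsilon_2)$ (Proposition \ref{prop-period}).

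Our first result eliminates the integrals $I_j$ along a curve of solutions. All transcendence degrees in this paper are over $\C$.

\begin{theorem}\label{thm-relations}
Along any real-analytic arc in $\cH$, the function $M+\overline M$ is constant, and
\[
\td\C\big(P,Q,R,M,\overline P,\overline Q,\overline R,\overline M,\kappa\big)\leq 7 .
\]
\end{theorem}

These relations turn out to be too many for a nonconstant arc.

\begin{theorem}\label{thm-discrete}
Every point of $\cH$ is isolated.
\end{theorem}

Combining this with the compactness theorem of \cite{BB2}, we obtain our main result.

\begin{theorem}\label{thm-main}
Up to similarities of $\R^3$, there are only finitely many complete embedded minimal surfaces of genus one with one end.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We do not prove the uniqueness conjecture, and our argument gives no explicit bound for the number of surfaces. Nor does it show that the solutions are nondegenerate.
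\item Theorem \ref{thm-discrete} uses neither embeddedness nor \cite{BB2}. It already implies that there are only countably many genus-one helicoids.
\end{enumerate}
\end{remark}

\section{Weierstrass data of genus-one helicoids}\label{sec-pre}

In this section, we recall the results on minimal surfaces that we need and derive the period problem. A minimal surface with Gauss map $g$ and height differential $dh$ is given by
\[
\operatorname{Re}\int\Big(\tfrac12(g^{-1}-g),\ \tfrac i2(g^{-1}+g),\ 1\Big)dh .
\]
The zeros of $dh$ are the zeros and poles of $g$, with the same multiplicities. The map is single-valued if and only if, on every cycle,
\begin{equation}\label{eq-closing}
\operatorname{Re}\oint dh=0,\qquad \oint g\,dh=\overline{\oint g^{-1}dh}.
\end{equation}

\begin{theorem}[\cite{BB1}; see also \cite{CM,MP}]\label{thm-end}
A nonflat complete embedded minimal surface in $\R^3$ with finite genus and one end is conformally a compact Riemann surface minus one point. After a rotation, $dh$ has a double pole at this point, and $dg/g-ib\,dh$ is holomorphic there for some $b\in\R\setminus\{0\}$.
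\end{theorem}

In this position we say that the surface has a vertical axis. Multiplying the surface by $b$, which is a similarity, we can make $b=1$.

\begin{theorem}[\cite{BB2}]\label{thm-compact}
Every sequence of genus-one helicoids has a subsequence which, after rigid motions and homotheties, converges smoothly and with multiplicity one on compact subsets of $\R^3$ to a genus-one helicoid.
\end{theorem}

From now on, a prime on a function of $z$ denotes $d/dz$, and we write
\[
x=\wp(z)-P,\quad y=\wp'(z),\quad r=\frac RQ,\quad S=\frac R2+MQ,\quad f=\frac{y+Q}{x}+r .
\]
Since $g_2=12P^2-2R$ and $\zeta(z-a)-\zeta(z+a)+2\zeta(a)=Q/x$, we have
\begin{equation}\label{eq-curve}
\begin{gathered}
y^2=4x^3+12Px^2+2Rx+Q^2,\qquad y'=6x^2+12Px+R,\\
\gamma:=\frac{G'}{G}=-2x-2M+\frac Qx,\qquad G(z)G(-z)=1 .
\end{gathered}
\end{equation}
The function $f$ has simple poles at $0$ and $a$, and it vanishes at $-a$. Hence $Gx\,dz$ and $Gf\,dz$ are holomorphic on the punctured torus, and their periods depend only on the homology class of the cycle. Besides $I_j=\oint_{c_j}Gx\,dz$, we will use $K_j=\oint_{c_j}Gf\,dz$.

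\begin{lemma}\label{lem-indep}
The vectors $I$ and $K$ are linearly independent for every $\omega\in\cT$.
\end{lemma}

\begin{proof}
Suppose that $k_1I+k_2K=0$. Then $G(k_1x+k_2f)dz=dF$ with $F$ holomorphic on the punctured torus. In the coordinate $u=1/z$ we have $dF=e^{2u}O(1)\,du$ for $|u|\geq\rho$, with $\rho$ large. So $F$ has the same limit along all horizontal lines as $\operatorname{Re}u\to-\infty$, and we may take this limit to be $0$.

Integration along these lines gives $F=O(|e^{2u}|)$ where $|\operatorname{Im}u|\geq\rho$ or $\operatorname{Re}u\leq-\rho$. Integration along vertical segments extends this bound to the half-strip $\operatorname{Re}u\geq\rho$, $|\operatorname{Im}u|\le\rho$. Thus $F/G$ is bounded near $z=0$, so it is an elliptic function with at most one simple pole, at $a$. It is therefore constant, and it vanishes at $-a$. Hence $k_1x+k_2f=0$, which forces $k_1=k_2=0$.
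\end{proof}

\begin{proposition}\label{prop-period}
Every genus-one helicoid is similar to the surface with data $g=G$, $dh=2ix\,dz$, for some $(\epsilon_1,\epsilon_2)$ and some $\omega\in\cH$. Conversely, these data satisfy \eqref{eq-closing} for every $\omega\in\cH$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm-end} with $b=1$. Put the end at $0\in\C/\Lambda$, and scale $z$ so that $i\,dh=-2(\wp(z)-P)dz$ for a constant $P$. The form $dg/g$ has no residue at $0$, so $g$ has as many zeros as poles. Since $dh$ has two zeros, $g$ has a simple zero at a point $a$ and a simple pole at $-a$, where $P=\wp(a)$ and $2a\notin\Lambda$. Comparing logarithmic derivatives, we get
\[
g=C_0\,e^{2\zeta(z)+2\mu z}\,\frac{\sigma(z-a)}{\sigma(z+a)}
\]
for some constants $C_0,\mu$. This function is periodic if and only if $(a-1)\eta_j-\mu\omega_j\in\pi i\Z$ for $j=1,2$. By the Legendre relation, this means that $(a-1,\mu)=\sum\epsilon_j(\omega_j,\eta_j)$ with $\epsilon_j\in\frac12\Z$. Changing $a$ by a period, we obtain \eqref{eq-data} and $g=C_0G$.

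The periods of $dh$ are $-2iN$, so the first condition in \eqref{eq-closing} says that $N$ is real. The substitution $z\mapsto-z$ shows that $G^{-1}x\,dz$ has the same periods as $Gx\,dz$. Hence the second condition reads $|C_0|^2I=-\overline I$. Since $I\neq0$ by Lemma \ref{lem-indep}, it is equivalent to $|C_0|=1$ and $I\in i\R^2$. A rotation about the vertical axis makes $C_0=1$.
\end{proof}

Let $Z(z)=\zeta(z)-sz-\kappa\bar z$ be Hecke's $\Lambda$-periodic modification of $\zeta$. By \eqref{eq-s}, $N$ is real if and only if $s+P=\kappa$. Therefore, on $\cH$ we have
\begin{equation}\label{eq-vertical}
s+P=\kappa,\qquad N=\kappa(\omega+\overline\omega),\qquad M=Z(a)+2\kappa .
\end{equation}

\section{Differential equations for the periods}\label{sec-ode}

In this section, we compute the derivatives of $N$ and $I$ on $\cT$. Since $\det(N,\omega)=2\pi i$, the holomorphic vector fields
\[
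X=-\sum_j\omega_j\frac{\partial}{\partial\omega_j},\qquad Y=-\sum_jN_j\frac{\partial}{\partial\omega_j}
\]
form a frame on $\cT$.

\begin{proposition}\label{prop-ode}
On $\cT$ we have
\begin{equation}\label{eq-table}
\begin{aligned}
XP&=2P+Q,& YP&=\tfrac23R+MQ,\\
XQ&=3Q+R,& YQ&=6PQ+MR,\\
XR&=4R+12PQ,\qquad& YR&=3Q^2+6PR+12MPQ,\\
XM&=M+Q,& YM&=S-\tfrac12Q,
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq-periods}
\begin{aligned}
XN&=N+Q\omega,& YN&=S\omega,\\
XI&=rI+MK,& YI&=QI-\tfrac12QK,\\
XK&=-4I-rK,\qquad& YK&=(r^2-12P)I-QK .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Consider the lifts
\[
\tX=X-z\partial_z,\qquad \tY=Y-(\zeta(z)+Pz)\partial_z .
\]
They commute with the translations $z\mapsto z+\omega_j$ and with $z\mapsto-z$, and they satisfy
\begin{equation}\label{eq-comm}
(\tX\varphi)'=\tX\varphi'-\varphi',\qquad(\tY\varphi)'=\tY\varphi'+x\varphi' .
\end{equation}
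Recall the formulas of Frobenius and Stickelberger \cite{FS}: for $D=\sum\eta_j\partial/\partial\omega_j$,
\begin{equation}\label{eq-FS}
(D+\zeta\partial_z)\zeta=\tfrac12\wp'-\tfrac1{12}g_2z,\qquad D\eta_j=-\tfrac1{12}g_2\omega_j .
\end{equation}
Since $Y=-D+PX$, these formulas and homogeneity give
\[
\tX\zeta=\zeta,\quad X\eta_j=\eta_j,\quad
\tY\zeta=-\tfrac12y+\tfrac1{12}g_2z+P\zeta,\quad Y\eta_j=\tfrac1{12}g_2\omega_j+P\eta_j .
\]
By \eqref{eq-comm}, $\tX$ multiplies $\wp,y,y'$ by $2,3,4$ respectively, and
\[
\tY\wp=2x^2+6Px+\tfrac23R,\quad \tY y=3xy+6Py,\quad \tY y'=3y^2+(2x+6P)y'.
\]
Moreover, $Xa=1-a$ and $Ya=M-\zeta(a)-Pa$. So for any function $\varphi(z,\omega)$,
\[
X[\varphi(a)]=(\tX\varphi)(a)+\varphi'(a),\qquad Y[\varphi(a)]=(\tY\varphi)(a)+M\varphi'(a).
\]
Applying this to $\varphi=\wp,y,y',\zeta$, we obtain \eqref{eq-table} and the first line of \eqref{eq-periods}. It follows that
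\begin{gather*}
\tX x=2x-Q,\qquad \tY x=2x^2+6Px-MQ,\\
Xr=r+12P-r^2,\qquad Yr=3Q+M(12P-r^2),\\
\tX f-f=\frac Rx+\frac{Q(y+Q)}{x^2}+12P-r^2,\qquad \tY f=y+Q+M(\tX f-f).
\end{gather*}

Next, we claim that
\begin{equation}\label{eq-logG}
\tX\log G=-\frac yx,\qquad \tY\log G=-y-M\frac yx .
\end{equation}
Indeed, $(y/x)'=2x-R/x-Q^2/x^2$ by \eqref{eq-curve}, and the formulas above give
\[
\tX\gamma-\gamma=-(y/x)',\qquad \tY\gamma+x\gamma=-y'-M(y/x)' .
\]
By \eqref{eq-comm}, the two sides of each equation in \eqref{eq-logG} have the same $z$-derivative. They are odd in $z$, so they agree.

Put $\nabla\varphi=\varphi'+\gamma\varphi$, so that $G\,\nabla\varphi\,dz=d(G\varphi)$ has no periods when $\varphi$ is elliptic. From \eqref{eq-curve},
\begin{align*}
\nabla x&=y+Q-2x^2-2Mx,\\
\nabla f&=2(1-r)x-2(y+Q)-2Mf,\\
\nabla(y+Q)&=6x^2+12Px-2(x+M)(y+Q)+Qf .
\end{align*}
Along the fibres, the Lie derivatives of $dz$ are $\mathcal L_{\tX}dz=-dz$ and $\mathcal L_{\tY}dz=x\,dz$. Hence
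\begin{align*}
\mathcal L_{\tX}(Gx\,dz)&=G\,(x-y-Q)\,dz=G\,\big(rx+Mf+\tfrac12\nabla f\big)dz,\\
\mathcal L_{\tY}(Gx\,dz)&=G\,\big(3x^2+6Px-xy-M(y+Q)\big)dz\\
&=G\,\big(Qx-\tfrac12Qf+\tfrac12\nabla(y+Q)\big)dz,\\
\mathcal L_{\tX}(Gf\,dz)&=G\,(-4x-rf)\,dz,\\
\mathcal L_{\tY}(Gf\,dz)&=G\,\big((x-y)f+y+Q-M(4x+rf)\big)dz\\
&=G\,\big((r^2-12P)x-Qf+2\nabla x+\tfrac r2\nabla f\big)dz .
\end{align*}
In the last step we used $xf=y+Q+rx$ and $yf=4x^2+12Px+Qf+r(y+Q)$. Integrating over $c_j$ gives the remaining formulas in \eqref{eq-periods}.
\end{proof}

\begin{lemma}\label{lem-det}
The function $\det(I,K)$ is a nonzero, purely imaginary constant on $\cT$.
\end{lemma}

\begin{proof}
The system for $(I,K)$ in \eqref{eq-periods} is trace-free and $\cT$ is connected, so $\det(I,K)$ is constant. It is nonzero by Lemma \ref{lem-indep}.

We evaluate it at a point with $\omega_1\in\R$ and $\omega_2\in i\R$. There $\bar a-a\in\Lambda$, so $P,Q,R,M$ are real. By \eqref{eq-curve}, it follows that $\overline{G(\bar z)}=\pm G(z)$. Complex conjugation preserves the class of $c_1$ and reverses that of $c_2$. Hence $(\overline I_1,\overline K_1)=\pm(I_1,K_1)$ and $(\overline I_2,\overline K_2)=\mp(I_2,K_2)$, so the determinant is purely imaginary.
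\end{proof}

\section{Relations along a curve of solutions}\label{sec-relations}

In this section, we prove Theorem \ref{thm-relations}. The cancellation in Step 2 reflects the Lagrangian nature of period maps of minimal surfaces (compare P\'erez and Ros \cite{PR}). The resulting cubic form is analogous to the one of Donagi and Markman \cite{DM}.

\begin{proof}[Proof of Theorem \ref{thm-relations}]
Let $\omega(t)$ be a real-analytic arc in $\cH$, which we may assume to be nonconstant. A dot denotes $d/dt$. Write the velocity of the arc as $pX+qY$, with complex-valued functions $p,q$, and put
\begin{gather*}
\theta=Qp+Sq,\qquad \vartheta=Mp-\tfrac12Qq,\\
\alpha=rp+Qq,\qquad\beta=-4p+(r^2-12P)q .
\end{gather*}
By Proposition \ref{prop-ode}, $\dot M=\theta+\vartheta$ and
\begin{equation}\label{eq-arc}
\dot N=pN+\theta\omega,\quad \dot\omega=-qN-p\omega,\quad
\dot I=\alpha I+\vartheta K,\quad \dot K=\beta I-\alpha K .
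\end{equation}

\medskip
\textbf{Step 1: The linear relations.}
Since $N$ is real and $I$ is purely imaginary along the arc, the determinants $\det(N,\dot N)=2\pi i\theta$ and $\det(I,\dot I)=\vartheta\det(I,K)$ are real. By Lemma \ref{lem-det}, $\theta$ and $\vartheta$ are purely imaginary. In particular,
\begin{equation}\label{eq-energy}
M+\overline M=c\quad\text{for a constant } c .
\end{equation}
The reality of $\dot N$ now gives $(p-\bar p)N+\theta(\omega+\overline\omega)=0$. By \eqref{eq-vertical}, this means $\kappa(p-\bar p)+\theta=0$. Altogether,
\begin{equation}\label{eq-linear}
\begin{pmatrix}
Q&S&\overline Q&\overline S\\[2pt]
M&-\frac12Q&\overline M&-\frac12\overline Q\\[2pt]
Q+\kappa&S&-\kappa&0
\end{pmatrix}
\begin{pmatrix}p\\ q\\ \bar p\\ \bar q\end{pmatrix}=0 .
\end{equation}
Note that this matrix involves neither $P$ nor $\overline P$.

\medskip
\textbf{Step 2: The cubic relation.}
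Differentiating \eqref{eq-arc}, we get
\begin{align*}
\det(\dot N,\ddot N)&=2\pi i\,\big[p\dot\theta-\theta(\dot p+p^2-\theta q)\big],\\
\det(\dot I,\ddot I)&=\det(I,K)\,\big[\alpha\dot\vartheta-\vartheta(\dot\alpha+\alpha^2+\vartheta\beta)\big].
\end{align*}
The left-hand sides are real, so the sum $C$ of the two brackets satisfies
\begin{equation}\label{eq-cubic}
C+\overline C=0 .
\end{equation}
The terms containing $\dot p,\dot q$ add up to $S(p\dot q-q\dot p)$ in the first bracket and to $-S(p\dot q-q\dot p)$ in the second. So they cancel, and
\begin{align*}
C={}&p(p\dot Q+q\dot S)-\theta(p^2-\theta q)+\alpha\big(p\dot M-\tfrac12q\dot Q\big)\\
&-\vartheta(p\dot r+q\dot Q)-\vartheta(\alpha^2+\vartheta\beta).
\end{align*}
By \eqref{eq-table}, $C=C(p,q;P,Q,R,M)$ is a homogeneous cubic form in $(p,q)$ with coefficients in $\Q[P,Q^{\pm1},R,M]$. We only need its dependence on $P$. Modulo terms free of $P$,
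\begin{gather*}
\dot Q\equiv6PQq,\qquad \dot S\equiv6PQp+3P(R+4MQ)q,\qquad \dot M\equiv0,\\
\dot r\equiv12P(p+Mq),\qquad \beta\equiv-12Pq .
\end{gather*}
Therefore
\begin{equation}\label{eq-dC}
\begin{aligned}
\frac{\partial C}{\partial P}&=12Qp^2q+3(R+4MQ)pq^2-3Q\alpha q^2-12\vartheta(p^2+Qq^2)\\
&=-12Mp^3+18Qp^2q+3Q^2q^3 .
\end{aligned}
\end{equation}

\medskip
\textbf{Step 3: Elimination of the velocity.}
Regard the nine quantities in the theorem as independent variables. Let $(p_1,q_1,p_2,q_2)$ be the vector of signed $3\times3$ minors of the matrix in \eqref{eq-linear}. This vector spans the kernel when the rank is $3$, and it is zero otherwise. Define
\[
\Phi=C(p_1,q_1;P,Q,R,M)+C(p_2,q_2;\overline P,\overline Q,\overline R,\overline M).
\]
Wherever the velocity is nonzero, the vector of minors is a multiple of $(p,q,\bar p,\bar q)$. By \eqref{eq-cubic} and homogeneity, $\Phi$ vanishes along the arc.

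It remains to check that $\Phi$ does not vanish identically on the hyperplane \eqref{eq-energy} in $\C^9$. Choose a point of this hyperplane with $Q=\overline Q=1$, $\kappa=0$, $R=-2M$ and $\overline R=-2\overline M$. Then $S=\overline S=0$, the matrix has rank $3$, and its kernel is spanned by $(0,1,0,-1)$. So $p_1=0$ and $q_1\neq0$. Since the minors do not depend on $P$, \eqref{eq-dC} gives $\partial\Phi/\partial P=3q_1^3\neq0$ at this point. Thus the image of the arc in $\C^9$ lies in an algebraic set of dimension at most $7$.
\end{proof}

\section{Transcendence of elliptic periods along arcs}\label{sec-AS}

In this section, we prove the lower bound for transcendence degrees that we need. It is a case of the Ax--Schanuel theorem for flat connections of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Theorem A]{BCFN}; see also Bakker and Tsimerman \cite{BT}. We include a proof, which follows their method and that of Ax \cite{Ax}.

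Let $\Lambda(t)$ and $\Lambda^*(t)$ be lattices whose bases $\omega_j(t)$ and $\omega_j^*(t)$ are real-analytic on an interval. Let $a(t)\notin\Lambda(t)$ and $a^*(t)\notin\Lambda^*(t)$ be real-analytic as well. Assume that $\omega_2/\omega_1$ and $\omega^*_2/\omega^*_1$ are nonconstant. A \emph{rational period} of $\Lambda$ is a linear combination of the functions $\omega_1,\omega_2$ with constant rational coefficients. We define two integers $k,l$ as follows.
\begin{itemize}
\item Suppose that multiplication by some function $\lambda(t)$ maps the rational periods of $\Lambda$ onto those of $\Lambda^*$. Then $k=1$, and $l$ is the dimension of the $\Q$-span of $\lambda a$ and $a^*$ modulo the rational periods of $\Lambda^*$.
\item Otherwise $k=2$, and $l$ counts those of $a,a^*$ which are not rational periods of their lattices.
\end{itemize}

\begin{proposition}\label{prop-AS}
Let $L$ be the field of functions of $t$ generated over $\C$ by $g_2,g_3,\wp(a),\omega_j,\eta_j,a,\zeta(a)$ and the same quantities for $(\Lambda^*,a^*)$. Then
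\[
\td L\geq3k+2l+1 .
\]
\end{proposition}

\begin{proof}
Let $B$ be the smooth variety of all $(g_2,g_3,P,Q)$ with $Q^2=4P^3-g_2P-g_3$ and $g_2^3\neq27g_3^2$. Writing $P=\wp(a)$ and $Q=\wp'(a)$, we obtain the multivalued matrix
\[
\Pi=\begin{pmatrix}\omega_1&\omega_2&a\\ \eta_1&\eta_2&\zeta(a)\\0&0&1\end{pmatrix}
\]
on $B$. It satisfies $d\Pi=\Theta\Pi$ for an algebraic $1$-form $\Theta$. This is the Gauss--Manin connection, and it can be read off from \eqref{eq-FS}. We use the same letters for the direct sum of two copies over $B^2$.

Our data define an arc $w(t)$ in $B^2\times\mathrm{GL}_3^2$ which lies on the graph of a branch of $\Pi$. Let $W$ be its Zariski closure. By analyticity, $W$ is irreducible, every subarc is Zariski dense in $W$, and $\dim W=\td L$. Denote by $T$ the coordinate in $\mathrm{GL}_3^2$, and put
\[
m=\Pi^{-1}T,\qquad \Omega=m^{-1}dm=T^{-1}dT-T^{-1}\Theta T .
\]
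The map $m$ is multivalued and equals $1$ on the arc, while the form $\Omega$ is algebraic. Let $W^\circ$ be the dense open subset of the smooth locus of $W$ where $\Omega|_W$ has maximal rank. Fix $t_0$ with $w(t_0)\in W^\circ$ and $\dot w(t_0)\neq0$.

\medskip
\textbf{Step 1: The image of $\Omega$.}
By the constant rank theorem, $m$ maps a neighborhood of $w(t_0)$ in $W^\circ$ onto a submanifold through $1$. Let $\mathfrak h$ be the tangent space of this submanifold at $1$. Then $\Omega(T_wW)=\mathfrak h$ at all points $w=w(t)$ with $t$ near $t_0$. The map $w\mapsto\Omega(T_wW)$ to the Grassmannian is algebraic on $W^\circ$, so it is constant by Zariski density. The equation $d\Omega=-\Omega\wedge\Omega$ then shows that $\mathfrak h$ is a Lie algebra. Since $\Omega(\dot w)=0$, we have
\[
\dim W\geq\dim\mathfrak h+1 .
\]

The analytic continuation of $m$ in $W^\circ$ stays in the connected Lie subgroup $H$ with Lie algebra $\mathfrak h$. Hence $H$ contains the monodromy group of $\Pi$ over $W^\circ$. Let $\mathfrak g$ be the Lie algebra of the Zariski closure of this monodromy group. A linear Lie algebra and its algebraic hull have the same derived algebra \cite[\S7.9]{Borel}. Therefore $\mathfrak h\supset[\mathfrak g,\mathfrak g]$.

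\medskip
\textbf{Step 2: The monodromy.}
Over $W^\circ$ we have two non-isotrivial families of elliptic curves, each with a section. The algebra $\mathfrak g$ is defined over $\Q$ and lies in $(\mathfrak{sl}_2\ltimes\C^2)^2$. Let $\mathfrak s$ be its image in $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, and let $\mathfrak u\subset\C^2\oplus\C^2$ be the kernel. Since both $j$-invariants are nonconstant, $\mathfrak s$ surjects onto both factors.

If $\mathfrak s$ is a proper subalgebra, it is the graph of an automorphism. The two rational local systems of periods then become isomorphic on a finite cover. They are absolutely irreducible, so by the theorem of the fixed part \cite[\S4.1]{De} the isomorphism preserves the Hodge structures. Thus the two families are isogenous, and $k=1$. Conversely, if $k=1$, then the two $j$-invariants satisfy a modular equation along the arc and hence on $W^\circ$, so the families are isogenous on a finite cover. Consequently, $\dim\mathfrak s=3k$.

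Suppose that $\dim\mathfrak u<2l$. Since $\mathfrak u$ is a rational $\mathfrak s$-submodule, there is a non-torsion section whose algebraic monodromy group contains no nonzero translation. For $k=2$ it is one of the two given sections. For $k=1$ it is an integral combination of them, formed by means of the isogeny. Because $H^1(\mathfrak{sl}_2,\C^2)=0$, the monodromy cocycle of this section is a rational coboundary on a finite cover. However, a section of a non-isotrivial elliptic family with this property is torsion, by Manin's theorem of the kernel \cite{Ma} (see also \cite[\S4.1]{De}). This contradiction shows that $\dim\mathfrak u\geq2l$.

Finally, $\mathfrak u$ has no trivial $\mathfrak s$-summand, so $\mathfrak g=[\mathfrak g,\mathfrak g]$. Thus $\dim\mathfrak h\geq3k+2l$, and the proof is complete.
\end{proof}

We also recall how $s$ and $Z$ behave under isogenies. For a sublattice $\Lambda_0\subset\Lambda$, we have the classical distribution relation
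\[
Z_\Lambda(z)=\sum_{e\in\Lambda/\Lambda_0}Z_{\Lambda_0}(z+e),
\]
since the difference of the two sides is entire, periodic and odd. Moreover, $Z(u+v)-Z(u)-Z(v)$ is a rational function of the values of $\wp,\wp'$ at $u$ and $v$. In particular, the values of $\wp$ and $Z$ at a rational period outside $\Lambda$ are algebraic over $\C(g_2,g_3)$.

Now let $\Lambda_1(t)$ have the same rational periods as $\Lambda(t)$, and let $d=\operatorname{area}(\C/\Lambda)/\operatorname{area}(\C/\Lambda_1)$, which is a constant. Pass to a common sublattice and apply these two relations; for $s$, compare the coefficients of $z$ at $z=0$. We obtain the following.
\begin{enumerate}
\item[(D1)] The functions $g_2(\Lambda_1)$, $g_3(\Lambda_1)$ and $s(\Lambda_1)-d\,s(\Lambda)$ are algebraic over $\C(g_2,g_3)$.
\item[(D2)] If $a$ is not a rational period, $n\in\Q\setminus\{0\}$, and $e$ is a rational period, then $Z_{\Lambda_1}(na+e)-dn\,Z_\Lambda(a)$ is algebraic over $\C(g_2,g_3,\wp(a))$.
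\end{enumerate}

\section{Proof of the main theorem}\label{sec-proof}

We first show that the period problem has no curve of solutions.

\begin{proof}[Proof of Theorem \ref{thm-discrete}]
The set $\cH$ is real-analytic in $\cT$. If it has a non-isolated point, it contains a nonconstant real-analytic arc $\omega(t)$. We derive a contradiction in three steps.

\medskip
\textbf{Step 1: The ratio $\omega_2/\omega_1$ is nonconstant.}
Otherwise $\Lambda=u^{-1}\Lambda_0$ and $\delta=u^{-1}\delta_0$, where $\Lambda_0,\delta_0$ are fixed and $u(t)$ is nonconstant. By homogeneity, the equation $s+P=\kappa$ becomes
\[
\bar u=F(u),\qquad F(u):=\frac{u\,\big(s(\Lambda_0)+\wp(u+\delta_0;\Lambda_0)\big)}{\kappa(\Lambda_0)} .
\]
Put $F^*(u)=\overline{F(\bar u)}$. Then $F^*(F(u))=u$ along the arc, and hence on the whole complement of the poles of $F$ in $\C$. So $F$ is injective there. This is impossible, since $F$ has double poles.

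We may therefore apply Proposition \ref{prop-AS} with $(\Lambda^*,a^*)=(\overline\Lambda,\bar a)$. Note that
\begin{equation}\label{eq-kappa}
\overline\omega_1\omega_2-\omega_1\overline\omega_2=2\pi i/\kappa .
\end{equation}
Also $a=1+\delta$, $s=\kappa-P$, $\eta_j=s\omega_j+\kappa\overline\omega_j$ and $\zeta(a)=M-P+\mu$. Hence $L$ is generated by
\begin{equation}\label{eq-gen}
\omega_1,\ \omega_2,\ g_2,\ g_3,\ P,\ M\quad\text{and their complex conjugates}.
\end{equation}
Moreover, $a$ is a rational period of $\Lambda$ if and only if the constant $1$ is. The same holds for $\bar a$ and $\overline\Lambda$. Thus $l=0$ exactly when $1$ is a rational period, and otherwise neither $a$ nor $\bar a$ is a rational period.

\medskip
\textbf{Step 2: The case $k=2$.}
Here $l=2$ or $l=0$.

If $l=2$, then $\td L\geq11$. On the other hand, $g_2$ and $g_3$ are polynomials in $P,Q,R$. By \eqref{eq-kappa}, adjoining $\omega_j,\overline\omega_j$ to a field containing $\kappa$ raises its transcendence degree by at most $3$. So Theorem \ref{thm-relations} and \eqref{eq-gen} give $\td L\leq7+3$, a contradiction.

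If $l=0$, then $\td L\geq7$. Since $1$ is a rational period, $\td\C(\omega_1,\omega_2)\leq1$. The functions $P$ and $Z(a)=M-2\kappa$ are algebraic over $\C(g_2,g_3)$, and likewise for their conjugates. By \eqref{eq-gen}, $\td L\leq2(1+2)=6$, a contradiction.

\medskip
\textbf{Step 3: The case $k=1$.}
Now $\Lambda_1=\lambda^{-1}\overline\Lambda$ has the same rational periods as $\Lambda$, and $d=|\lambda|^2$ is constant. Put
\[
L_0=\C(\omega_1,\omega_2,\lambda,g_2,g_3,P).
\]
This field contains $\overline\omega_j$, $\bar\lambda$, $\kappa$ and $s$. By (D1) and homogeneity, $\bar g_2$, $\bar g_3$ and $\bar s=\lambda^{-2}s(\Lambda_1)$ are algebraic over $L_0$. Then so is $\overline P=\kappa-\bar s$. By Theorem \ref{thm-relations}, $\overline M=c-M$. Hence
\begin{equation}\label{eq-L0}
L\ \text{ is algebraic over }\ L_0(M).
\end{equation}
In particular, $\td L\leq7$. This excludes $l=2$, for which Proposition \ref{prop-AS} gives $\td L\geq8$.

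If $l=0$, then $\td L\geq4$. But $1$ is a rational period of both $\Lambda$ and $\overline\Lambda$, so $\td\C(\omega_1,\omega_2)\leq1$ and $\lambda\in\C(\omega_1,\omega_2)$. Again $P$ and $M-2\kappa$ are algebraic over $\C(g_2,g_3)$. By \eqref{eq-L0}, $\td L\leq3$, a contradiction.

Finally, let $l=1$, so that $\td L\geq6$. Then $\bar a=\lambda(na+e)$ for some $n\in\Q\setminus\{0\}$ and some rational period $e$ of $\Lambda$. Since $a=1+\delta$, we get
\begin{equation}\label{eq-lambda}
1=\lambda(n+e_0)\quad\text{for a rational period } e_0 \text{ of }\Lambda .
\end{equation}
So $\lambda\in\C(\omega_1,\omega_2)$ and $\td L_0\leq5$. By (D2), the function
\[
\overline{Z(a)}-n\bar\lambda Z(a)=\lambda^{-1}\big(Z_{\Lambda_1}(na+e)-dn\,Z(a)\big)
\]
is algebraic over $L_0$. On the other hand, $Z(a)+\overline{Z(a)}=c-4\kappa$ by \eqref{eq-vertical} and \eqref{eq-energy}. Therefore $(1+n\bar\lambda)Z(a)$ is algebraic over $L_0$.

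The factor $1+n\bar\lambda$ does not vanish identically. Indeed, $n\lambda\equiv-1$ and \eqref{eq-lambda} would give $e_0=-2n$, so that $1$ would be a rational period and $l=0$. Hence $Z(a)$, and with it $M$, is algebraic over $L_0$. By \eqref{eq-L0}, $\td L\leq5$, a contradiction. The proof of Theorem \ref{thm-discrete} is complete.
\end{proof}

Now we can prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose that there is a sequence $\Sigma_n$ of pairwise non-similar genus-one helicoids. By Theorem \ref{thm-compact} and the compactness of the rotation group, we may assume that every $\Sigma_n$ has a vertical axis, and that $\Sigma_n$ converges smoothly with multiplicity one to a genus-one helicoid $\Sigma$. We orient the surfaces compatibly with this convergence.

We first check that $\Sigma$ has a vertical axis. Each $\Sigma_n$ has exactly two points with vertical normal, so $\Sigma$ has at most two by Hurwitz's theorem. By Theorem \ref{thm-end} and Picard's theorem, the Gauss map of $\Sigma$ takes every value infinitely often, except for the two directions of its axis. Hence this axis is vertical. Let $b_n$ and $b$ be the constants of Theorem \ref{thm-end} for $\Sigma_n$ and $\Sigma$.

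Next we show that the Weierstrass data converge. A primitive $h$ of $dh$ is a conformal coordinate on the end of $\Sigma$. For large $\rho$, let $\Sigma^\rho$ be the complement of the end $\{|h|>\rho\}$. It is a compact surface of genus one which contains both points with vertical normal. For large $n$, there are embeddings $\phi_n$ of a neighborhood of $\Sigma^\rho$ into $\Sigma_n$ which converge smoothly to the inclusion. Since $\Sigma_n$ has genus one, $\Sigma_n\setminus\phi_n(\Sigma^\rho)$ is a punctured disc.

On this disc, a suitable primitive $h_n$ of $dh_n$ has a simple pole at the puncture, and it maps the boundary onto a curve converging smoothly to the circle $|h|=\rho$. By the argument principle, $h_n$ maps the punctured disc conformally onto the exterior of this curve. Interpolating between $\phi_n$ and $h_n^{-1}\circ h$ near $\partial\Sigma^\rho$, we get quasiconformal maps between the compactified tori. They preserve the punctures, and their dilatations tend to $1$.

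Hence the tori have flat coordinates in which the lattices converge, and in which the data $(g_n,dh_n)$ converge to $(g,dh)$ in the interior of $\Sigma^\rho$. In particular, the zeros and poles of $g_n$ converge to those of $g$. Each of the forms $dh_n$ and $dg_n/g_n$ is a linear combination of $dz$, $\wp\,dz$ and a form of the third kind with these poles. So their leading coefficients at $z=0$ converge as well, and $b_n\to b\neq0$.

Now normalize as in Proposition \ref{prop-period}. We obtain bases $\omega^{(n)}\to\omega$ and points $a_n\to a$. The half-integer coordinates of $a_n-1$ converge, so they are eventually equal to those of $a-1$. Thus $\omega^{(n)}$ and $\omega$ lie in the same set $\cH$ for large $n$. By Theorem \ref{thm-discrete}, $\omega^{(n)}=\omega$ for large $n$. Then $\Sigma_n$ is similar to $\Sigma$ for all large $n$, a contradiction. The proof is complete.
\end{proof}

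\end{document}
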